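# Fully Dynamic Exact Maximum Matching in Truly Subquadratic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The size of a maximum matching in a fully dynamic graph has been maintainable in subquadratic time per update since 2007. For the matching itself, the best bound on dense graphs has remained the $O(n^2)$ cost of one augmenting-path search. We maintain the edges of an exact maximum matching in $O(n^{1.870})$ worst-case time per update in general graphs, and $O(n^{1.804})$ in bipartite graphs. The algorithm is Monte Carlo and works against an adaptive adversary.

## 1. Introduction

A simple undirected graph on $n$ vertices undergoes edge insertions and deletions. After each update we must output the edges of a maximum-cardinality matching. Write $\mu(G)$ for the size of such a matching.

### Previous results

The folklore algorithm runs one augmenting-path search per update. It takes $O(m)$ time on $m$-edge graphs [GK18], which is $O(n^2)$ on dense graphs. The recent fast static algorithms [OAI26a, LLZ26] do not improve on this, since they read the whole graph. For bipartite graphs, $O(\mu^2)$ update time is known [BKZ26], which is again quadratic when $\mu=\Theta(n)$.

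Algebraic algorithms are faster but do not produce the matching. Sankowski [San07] maintained its *size* in subquadratic time, and van den Brand, Nanongkai and Saranurak [BNS19] improved the update time to $O(n^{1.407})$. In May 2026, van den Brand, Kumar and Zhang [BKZ26] maintained its *vertex set* in $\tilde O(n^{1.405})$ time. They record maintaining "a maximum matching (rather than just its size)" as an open problem. To my knowledge, no $O(n^{2-\varepsilon})$ bound was known, even for bipartite graphs with amortization and an oblivious adversary.

### New result

Fix a number $\omega\in(9/4,12/5]$ that exceeds the matrix multiplication exponent over $\mathbb C$.

**Theorem 1.** Let
$$\delta=\frac{3-\omega}{3\omega-1}\ \text{ for general graphs},\qquad \delta=\frac{1-(\omega-1)(\omega-2)}{2\omega-1}\ \text{ for graphs that stay bipartite.}$$
There is a randomized algorithm with $O(n^{5/2})$ preprocessing time that outputs the edges of a maximum matching after every update, in $\tilde O(n^{2-\delta})$ worst-case time. With high probability, all outputs are correct over any polynomially long update sequence, even if each update may depend on all earlier outputs.

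| Bound on the multiplication exponent | General graphs | Bipartite graphs |
|---|---|---|
| $2.371339$ [ADW+25] | $O(n^{1.898})$ | $O(n^{1.869})$ |
| $9/4$ [OAI26b] | $O(n^{1.870})$ | $O(n^{1.804})$ |

Thus the subquadratic bound does not depend on the recent preprint [OAI26b]. Section 8 gives consequences for disjoint paths and weighted matching.

### Approach

We start from the method that Bergamaschi, Henzinger, Probst Gutenberg, Vassilevska Williams and Wein [BHG+21] developed for dynamic spanners and shortest paths. They locate witnesses by multiplying a dynamic matrix inverse by a masked adjacency matrix. They use this expensive step for few edges, and obtain the rest by searching a sparse subgraph.

For exact matching the difficulty is to choose the mask. An augmenting path can have $\Theta(n)$ edges, and no approximation is allowed. We show that every graph splits into three parts that remain useful for many updates:

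- a possibly dense set $F$, of which every nearly maximum matching uses few edges;
- a sparse set $H$;
- expanders in which Edmonds' search needs to read few edges, provided it has read $H$.

The set $F$ serves as the mask. The inverse locates the few vertices at which a maximum matching uses $F$, and a graph search finds the rest of the matching.

## 2. Preliminaries

We use a word RAM, and $\tilde O$ hides polylogarithmic factors. "With high probability" (whp) means with probability $1-n^{-c}$ for any desired constant $c$. Assume that $n$ is large and even. We use integer parameters $t,k$ satisfying
$$2\le t\le n^{1/3},\qquad t^2\le k,\qquad kt\le n. \tag{1}$$

### Cited tools

**Matching duals.** A *dual* $\pi$ assigns numbers $y_v\ge0$ to vertices and numbers $z_B\ge0$ to a laminar family of odd vertex sets of size at least 3. Put
$$\pi(uv)=y_u+y_v+\sum_{B\ni u,v}z_B,\qquad \operatorname{val}(\pi)=\sum_v y_v+\sum_B z_B\frac{|B|-1}{2}.$$
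Every matching $M$ satisfies $\sum_{e\in M}\pi(e)\le\operatorname{val}(\pi)$.

Given $m$ edges with integer weights $w(e)\in[1,n]$, the Duan–Pettie algorithm [DP14, Section 3] finds, in $\tilde O((m+n)/\varepsilon)$ time, a matching $M$ and a dual $\pi$ such that
$$\pi(e)\ge w(e)\text{ for every edge},\qquad \operatorname{val}(\pi)\le(1+\varepsilon)w(M). \tag{2}$$
Indeed, its final dual has $\pi(e)\ge w(e)-\varepsilon'$ on all edges, $\pi(e)\le(1+4\varepsilon')w(e)$ on $M$, and $\operatorname{val}(\pi)=\sum_{e\in M}\pi(e)$. Take $\varepsilon'=\Theta(\varepsilon)$ and divide the dual by $1-\varepsilon'$.

**Expanders.** The volume of a vertex set is the sum of its degrees. A graph is a *$\phi$-expander* if every set $S$ with at most half the total volume has at least $\phi\operatorname{vol}(S)$ edges leaving it. For some $\phi=1/\operatorname{polylog}n$, one can whp partition the vertices of an $m$-edge graph into clusters that induce $\phi$-expanders, with at most $m/8$ edges between clusters. This takes $\tilde O(m+n)$ time [SW19].

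**Tutte matrices.** The Tutte matrix of a graph is its skew-symmetric adjacency matrix with one variable per edge. Its determinant is a nonzero polynomial exactly when the graph has a perfect matching. We evaluate the variables at random in a prime field of sufficiently large polynomial size. For a fixed graph, a nonzero determinant stays nonzero whp [Lov79].

Products, inverses and determinants of $b\times b$ matrices over this field take $O(b^\omega)$ time. This holds because the exponents over $\mathbb C$ and $\mathbb Q$ agree, and a fixed bilinear algorithm over $\mathbb Q$ works modulo every large prime [BCS97, Chapters 15–16].

### Edmonds' search

A *state* is a partition of the vertices into a set $A$ of *odd* vertices, a set $C$ of *unreached* vertices, and sets of odd cardinality called *blossoms*. Blossoms may be singletons, and their vertices are *even*. There are at most $(n+2)^n$ states. The *value* of a state is
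$$\nu=|A|+\frac{|C|}{2}+\sum_{\text{blossoms }B}\frac{|B|-1}{2}.$$

Call a blossom *large* if it has more than $n/k$ vertices, and *small* otherwise. There are at most $k$ large blossoms. In a given state, each edge belongs to exactly one of four classes:

- **Active:** it joins an even vertex to an unreached vertex, or joins two different blossoms.
- **Wasteful:** it joins an odd vertex to an odd vertex, an unreached vertex, or a large blossom.
- **Local:** it lies inside a small blossom.
- **Regular:** it lies inside $C$, lies inside a large blossom, or joins an odd vertex to a small blossom.

Given a matching $M$, Edmonds' search grows an alternating forest from all unmatched vertices. It processes active edges in any order. Each step grows the forest, merges blossoms, or finds an augmenting path. We use the following standard properties [Tar83, Chapter 9].

1. Until an augmenting path is found, the state has value $|M|$.
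2. A vertex only moves forward in the order unreached, odd, even. Blossoms only grow or merge.
3. Edges may be *supplied* during the search. If $m'$ edges are supplied, the total time is $\tilde O(n+m')$, including recovery of the augmenting path.

We store each vertex's blossom name explicitly and rename the smaller set at each merge. This causes $O(n\log n)$ name changes in total.

**Lemma 2.** Fix a state of value $\nu$ and a matching $M'$.

(a) If $M'$ has no active edge, then $|M'|\le\nu$.

(b) Suppose that $M'$ has at most $k$ active edges, and that a number $\mu$ satisfies $|M'|\le\mu$ and $\nu\le\mu+k$. Then at most $6(\mu-|M'|+k)$ edges of $M'$ are active or wasteful.

*Proof.* Let $M''$ be $M'$ without its active edges. Each edge of $M''$ touches $A$, lies inside $C$, or lies inside a blossom. Counting these three kinds gives $|M''|\le\nu$, which proves (a).

For (b), let $M''$ have $\alpha$ edges inside $A$, $\gamma$ edges between $A$ and $C$, and $\beta_B$ edges between $A$ and each blossom $B$. At most $|A|-\alpha$ of its edges touch $A$, and at most $(|C|-\gamma)/2$ lie inside $C$. Bound the number inside $B$ by $(|B|-\beta_B)/2$ if $B$ is large, and by $(|B|-1)/2$ otherwise. Then
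$$|M''|\le\nu-\alpha-\frac\gamma2-\sum_{B\text{ large}}\frac{\beta_B-1}{2}.$$
So the number of wasteful edges is
$$\alpha+\gamma+\sum_{B\text{ large}}\beta_B\le2(\nu-|M''|)+k\le2(\mu-|M'|)+5k.$$
Adding the at most $k$ active edges proves (b). ∎

## 3. A covering lemma

We show that any small edge set can be covered by a few large matchings, except for edges that large matchings rarely use. The exceptional set must have a short description, because we will take a union bound over it. This dichotomy is in the spirit of congestion balancing [BGS20, ABD22].

Let $\Pi$ be the set of duals whose entries are multiples of $n^{-2}$ in $[0,n^2]$. A laminar family has an $O(n\log n)$-bit description, so $|\Pi|=2^{O(n\log n)}$. Let $s=\lceil c\log n\rceil$ for a large constant $c$. Let $\mathcal F$ consist of all sets
$$\{\text{vertex pairs }e:\ \pi_i(e)\ge t+1\text{ for all }i\le s\},\qquad \pi_1,\dots,\pi_s\in\Pi. \tag{3}$$
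Then $|\mathcal F|=2^{O(n\log^2n)}$.

**Lemma 3.** Suppose we are given $G=(V,E)$, the number $\mu=\mu(G)$, and a set $R\subseteq E$ of size $\tilde O(nt)$. Whp we can compute $F\in\mathcal F$ and $H\subseteq E$ such that:

(a) Every matching of $G$ with at least $\mu-2k$ edges has at most $12kt$ edges in $F$.

(b) $H$ contains $R\setminus F$ and is a union of matchings $M_1,\dots,M_r$ with
$$\sum_{i=1}^r(\mu-|M_i|+k)\le 2|R|/t+k.$$

The time is $\tilde O(P)$, where $P=n^3/k$ for general graphs when $k\ge\sqrt n$, and $P=n^{2+o(1)}$ for bipartite graphs.

Note that (b) implies $r=\tilde O(n/k)$, and hence $|H|=\tilde O(n^2/k)$.

*Proof for general graphs.* We use Clarkson's reweighting method [Cla95], as applied to matching by Assadi [Ass24]. Maintain a set $U$ of uncovered edges, initially $R$. Give every edge of $E$ an *importance*, initially 1.

In each round, draw a set $Q$ by taking $\Theta((n^2/k)\log n)$ independent samples from $E$, in proportion to importance. On $Q\cup U$, let $w(e)=t+1$ for $e\in U$ and $w(e)=t$ otherwise. Apply (2) with $\varepsilon=k/(2n)$, and round the dual entries up to multiples of $n^{-2}$. Rounding adds at most 1 to the value, and $w(M)\le tn$. We obtain a matching $M$ and a dual $\pi\in\Pi$ with
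$$\pi\ge t\text{ on }Q,\qquad \pi\ge t+1\text{ on }U,\qquad \operatorname{val}(\pi)\le w(M)+kt.$$
There are two cases.

- **Primal round:** $w(M)\ge t\mu+kt$. Record $M$, add it to $H$, and remove its edges from $U$.
- **Dual round:** otherwise. Record $\pi$, which has $\operatorname{val}(\pi)\le t\mu+2kt$. Double the importance of every *violated* edge, meaning every $e\in E$ with $\pi(e)<t$.

Stop after $J=\lceil(n/k)\log_2n\rceil$ dual rounds. Choose $s$ recorded duals independently and uniformly, and define $F$ by (3).

*Proof of (b).* In a primal round, $w(M)=t|M|+|M\cap U|$. So at least $t(\mu-|M|+k)$ edges leave $U$. Summing over primal rounds gives the inequality in (b). Since $U$ only shrinks, every recorded dual is at least $t+1$ on the final set $U$. That set is therefore contained in $F$, and $R\setminus F\subseteq H$.

*Proof of (a).* Fix a round and a dual in $\Pi$ whose violated edges carry more than a $k/n$ fraction of the importance. The probability that $Q$ misses all these edges is $\exp(-\Theta(n\log n))$, with a constant of our choice. Take a union bound over $\Pi$ and over the rounds. Whp, every dual round then increases the total importance by a factor of at most $1+k/n$.

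The final total importance is thus at most $n^2e^{Jk/n}$. Hence each edge is violated in at most
$$2\log_2n+(Jk/n)\log_2 e\le4Jk/n$$
dual rounds. Also, whp every $e\in F$ has $\pi(e)\ge t+1$ for at least half of the recorded duals, because any other pair enters $F$ with probability at most $2^{-s}$.

Let $M'$ be a matching with $|M'|\ge\mu-2k$. Average the inequality $\operatorname{val}(\pi)\ge\sum_{e\in M'}\pi(e)$ over the recorded duals, and use $|M'|\le n/2$:
$$t\mu+2kt\ \ge\ t\Big(1-\frac{4k}{n}\Big)|M'|+\frac{|M'\cap F|}{2}\ \ge\ t\mu-4kt+\frac{|M'\cap F|}{2}.$$
This proves (a).

*Time.* There are $\tilde O(n/k)$ rounds. Evaluating a dual on all pairs takes $\tilde O(n^2)$ time, using lowest common ancestors in its laminar family. Importances are polynomially bounded, so sampling also takes $\tilde O(n^2)$ time. Each call to (2) takes $\tilde O((n^2/k+nt)\,n/k)=\tilde O(n^2)$ time, since $k\ge\sqrt n$ and $k\ge t$. ∎

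*Proof for bipartite graphs.* Put $r=\lfloor|R|/(kt)\rfloor+1$. Maximize
$$t\sum_{e\in E}a_e+(t+1)\sum_{e\in R}b_e$$
subject to $a_e\ge0$, $0\le b_e\le1$, and a total of at most $r$ on the variables incident to each vertex. The dual program minimizes $r\sum_vy_v+\sum_{e\in R}\lambda_e$ over $y,\lambda\ge0$, subject to
$$y_u+y_v\ge t\quad(uv\in E),\qquad y_u+y_v+\lambda_{uv}\ge t+1\quad(uv\in R).$$
This is a minimum-cost flow problem. Integral optimal primal and dual solutions can be found whp in $n^{2+o(1)}$ time [CKL+22], the latter from shortest-path distances in the residual network.

Let $H$ be the support of the primal solution, and let $F=\{uv:y_u+y_v\ge t+1\}$. Optimality gives $y_v\le t+1$, so $F\in\mathcal F$. If $e\in R\setminus F$, then $\lambda_e>0$, so $b_e=1$ by complementary slackness. Thus $R\setminus F\subseteq H$.

By Kőnig's edge-coloring theorem, the multigraph $a+b$ splits into matchings $M_1,\dots,M_r$. Taking $r$ copies of a maximum matching is feasible, so
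$$tr\mu\le\mathrm{OPT}\le t\sum_i|M_i|+|R|\le tr\mu+|R|.$$
Hence $\sum_i(\mu-|M_i|)\le|R|/t$. Together with $rk\le|R|/t+k$, this proves (b).

Finally, every matching $M'$ satisfies
$$t|M'|+|M'\cap F|\le\sum_vy_v\le\mathrm{OPT}/r\le t\mu+kt,$$
which proves (a). ∎

## 4. The decomposition

**Lemma 4.** Given a graph $G_0$ and $\mu_0=\mu(G_0)$, in $\tilde O(P)$ time we can compute edge sets $F,H\subseteq E(G_0)$ and a collection of subgraphs, called *pieces*, such that whp:

1. Every edge of $G_0$ lies in $F$, in $H$, or in a piece.
2. Every matching of $G_0$ with at least $\mu_0-2k$ edges has $O(kt\log n)$ edges in $F$.
3. $|H|=\tilde O(n^2/t)$.
4. Every piece is a bipartite $\phi$-expander, and every vertex lies in $O(\log n)$ pieces.
5. There are numbers $\Delta_X$, one per piece $X$, with $\sum_X\Delta_X=\tilde O(n^2/t)$ and the following property. Call a state *admissible* if its value is at most $\mu_0+k$ and at most $k$ edges of $H$ are active. In every admissible state, all but at most $\Delta_X$ edges of $X$ are regular.

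*Proof.* Maintain a set $D$ of remaining edges, initially $E(G_0)$. While $m=|D|>n^2/t$, perform the following steps, which form one *level*.

(i) Greedily find a cut containing at least half of $D$. Let $D'\subseteq D$ be the edges that cross it.

(ii) Sample each edge of $D'$ into $R$ independently with probability $p=c'nt\log^2n/m$, where $c'$ is a large constant. By (1), $p\le1$. Whp $|R|\le2pm=\tilde O(nt)$.

(iii) Apply Lemma 3 to the whole graph $G_0$ and the set $R$, obtaining $F'$ and $H'$. Add $F'\cap D'$ to $F$, and add $H'$ to $H$.

(iv) Compute an expander decomposition of $(V,D'\setminus F')$. The subgraphs induced by clusters with at least $m/(4n)$ vertices become pieces.

(v) Remove $F'\cap D'$ and the edges of the new pieces from $D$.

When the loop ends, add $D$ to $H$.

In one level, at most $m/8$ edges of $D'\setminus F'$ join different clusters. At most $m/8$ lie inside clusters with fewer than $m/(4n)$ vertices. So at least $m/4$ edges leave $D$, and there are $O(\log n)$ levels. The time bound and properties 1–4 follow.

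For property 5, fix a level. For each $\Phi\in\mathcal F$ and each state $\Sigma$, let $\operatorname{Bad}(\Phi,\Sigma)$ be the set of active or wasteful edges in $D'\setminus\Phi$. These are $2^{O(n\log^2n)}$ sets, all determined before $R$ is drawn. If such a set has at least $m/t$ edges, a Chernoff bound gives
$$|R\cap\operatorname{Bad}(\Phi,\Sigma)|\ge \tfrac p2\,|\operatorname{Bad}(\Phi,\Sigma)| \tag{4}$$
except with probability $\exp(-c'n\log^2n/8)$. For large $c'$, inequality (4) holds whp for all such sets simultaneously.

Now let $\Sigma$ be admissible. The matchings $M_i$ that form $H'$ cover $R\setminus F'$. Each is contained in $H$, so each has at most $k$ active edges. Lemmas 2(b) and 3(b) give
$$|R\cap\operatorname{Bad}(F',\Sigma)|\le6\sum_i(\mu_0-|M_i|+k)\le6\,(2|R|/t+k)\le30pm/t,$$
where we used $k\le n\le pm/t$. By (4), $|\operatorname{Bad}(F',\Sigma)|\le60m/t$.

The number of local edges is at most $n^2/k\le n^2/t^2\le m/t$. We may therefore set $\Delta_X=61m/t$ for every piece of this level. These pieces are vertex-disjoint, so there are at most $4n^2/m$ of them. Each level thus contributes $O(n^2/t)$ to $\sum_X\Delta_X$. ∎

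**Setting for Sections 5 and 6.** Fix a decomposition of $G_0$ with the properties in Lemma 4. The current graph $G$ is stored as an adjacency matrix and arises from $G_0$ by at most $k$ known updates. Thus $|\mu(G)-\mu_0|\le k$. We hold a matching $M$ of $G$ that is not perfect and has $|M|\ge\mu(G)-1$.

## 5. Locating the edges in $F$

This section decides whether $M$ is maximum. If it is not, we find a set $Z$ of $\tilde O(kt)$ vertices such that some maximum matching has all its $F$-edges inside $Z$.

For $0\le j\le n/2$, define a graph $\Gamma(G,j)$ on $5n$ vertices. It has three vertices $v,v',v''$ for each $v\in V$, and vertices $a_i,b_i$ for $1\le i\le n$. Its edges are:

- $uv$ for $uv\in E(G)\setminus F$, and $u''v''$ for $uv\in E(G)\cap F$;
- $vv'$ and $v'v''$ for every $v\in V$;
- $a_ib_i$ and $a_iv$ for every $i$ and every $v\in V$;
- $b_{2i-1}b_{2i}$ for $1\le i\le j$.

The *trace* of a perfect matching of $\Gamma(G,j)$ is the set of $v\in V$ for which it contains $vv'$.

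**Lemma 5.** A set $Z$ is the trace of a perfect matching of $\Gamma(G,j)$ if and only if $G$ has a matching with at least $n/2-j$ edges whose $F$-edges cover exactly $Z$.

*Proof.* Take a perfect matching of $\Gamma(G,j)$. If $v'$ is matched to $v$, then $v''$ is matched through an $F$-edge. Otherwise $v'$ is matched to $v''$, and $v$ is matched through an edge of $E(G)\setminus F$ or to some $a_i$. Projecting to $G$ therefore gives a matching whose $F$-edges cover exactly the trace. For $i>2j$, the only neighbor of $b_i$ is $a_i$. So the projected matching misses at most $2j$ vertices.

Conversely, suppose that a matching of $G$ misses $2j'\le2j$ vertices and that its $F$-edges cover exactly $Z$. Lift its edges to $\Gamma(G,j)$. Add $vv'$ for $v\in Z$ and $v'v''$ for $v\notin Z$. Match the missed vertices to $a_1,\dots,a_{2j'}$. Finally, add $b_{2i-1}b_{2i}$ for $i\le j'$ and $a_ib_i$ for $i>2j'$. ∎

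Write $\hat Y=\{v,v':v\in Y\}$ for $Y\subseteq V$.

**Procedure LOCATE.** Put $j=n/2-|M|-1$ and $\Gamma=\Gamma(G,j)$. If $\Gamma$ has no perfect matching, report that $M$ is maximum. Otherwise start with $Z=\emptyset$ and scan $V$ in a fixed order. Add $v$ to $Z$ whenever $\Gamma-\hat Z-\{v,v'\}$ has a perfect matching. Return $Z$.

**Lemma 6.** LOCATE correctly decides whether $M$ is maximum. If $M$ is not maximum, then $G$ has a maximum matching $M^*$ whose $F$-edges cover exactly the returned set $Z$. Moreover, $|Z|=O(kt\log n)$.

*Proof.* The first claim follows from Lemma 5. At the end of the scan, $\Gamma$ has a perfect matching whose trace contains $Z$. If this trace contained another vertex $v$, the same perfect matching would have made the test for $v$ succeed. So the trace equals $Z$.

Lemma 5 now gives a matching $M^*$ with at least $|M|+1$ edges, which is therefore maximum. The matching $M^*\cap E(G_0)$ has at least $\mu_0-2k$ edges and contains $M^*\cap F$. Property 2 of Lemma 4 bounds $|Z|=2|M^*\cap F|$. ∎

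We implement the tests with the inverse Tutte matrix, following [RV89], and batch the eliminations as in [MS04]. Give every possible edge on the $5n$ vertices a random field value. Call these values *faithful* on a graph if its evaluated Tutte matrix is nonsingular exactly when the graph has a perfect matching. Put $j_0=n/2-\mu_0$.

**Lemma 7.** After $O(n^\omega)$ preprocessing of $G_0$ and $F$, LOCATE can be executed in $\tilde O(n(kt)^{\omega-1})$ time. The execution is correct if the values are faithful on $\Gamma(G_0,j_0)$ and on the at most $n+1$ graphs that LOCATE tests.

*Proof.* Let $T_0$ and $T$ be the evaluated Tutte matrices of $\Gamma(G_0,j_0)$ and $\Gamma$. By Lemma 5 and faithfulness, $T_0$ is nonsingular. Precompute $N=T_0^{-1}$. We write $N[S]$ for the principal submatrix on an index set $S$.

Since $|j-j_0|\le k+1$, we have $T=T_0+I_S\Lambda I_S^{\mathsf T}$. Here $S$ is a known set of $O(k)$ indices, $I_S$ consists of the corresponding columns of the identity, and $\Lambda$ is a known $|S|\times|S|$ matrix. The matrix $T$ is nonsingular exactly when $I+N[S]\Lambda$ is, which settles the first test. In that case, the Woodbury identity gives
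$$T^{-1}=N-NI_S\Lambda\,(I+N[S]\Lambda)^{-1}I_S^{\mathsf T}N.$$
Fix $\ell=\Theta(kt\log n)$ that bounds $|Z|$. By this identity, any principal submatrix of $T^{-1}$ of order $O(\ell)$ can be computed in $O(\ell^\omega)$ time.

By Jacobi's complementary minor identity, the evaluated Tutte matrix of $\Gamma-\hat Y$ is nonsingular exactly when $T^{-1}[\hat Y]$ is. So the scan greedily adds vertices while keeping $T^{-1}[\hat Z]$ nonsingular.

Split the scan into consecutive blocks of at most $\ell$ vertices. On reaching a block $V_0$, compute $T^{-1}[\hat Z\cup\hat V_0]$. Eliminate the indices $\hat Z$ to obtain a Schur complement $\Omega$, indexed by $\hat V_0$. For every $Y\subseteq V_0$,
$$\det T^{-1}[\hat Z\cup\hat Y]=\det T^{-1}[\hat Z]\cdot\det\Omega[\hat Y].$$
It remains to run the greedy scan on $\Omega$, which we do recursively. For one vertex, test a $2\times2$ determinant. Otherwise, recurse on the first half of the vertices, eliminate the accepted indices, and recurse on the resulting Schur complement for the second half.

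The time for $b$ vertices satisfies $f(b)=2f(b/2)+O(b^\omega)$, so $f(b)=O(b^\omega)$. Over all blocks, the time is $O(\lceil n/\ell\rceil\ell^\omega)=\tilde O(n(kt)^{\omega-1})$. ∎

*Remark.* Let $T_F$ keep only the entries of $T$ that come from $F$. Comparing the diagonal entries of $TT^{-1}=I$ at $v'$ and $v''$ gives $(T_FT^{-1})_{v''v''}=T_{v'v}(T^{-1})_{vv'}$. So each test reads one entry of a masked matrix times an inverse, which is the kind of witness query used in [BHG+21].

## 6. Finding the augmenting path

**Lemma 8.** Suppose that $M$ is not maximum, and let $Z$ be the set from Lemma 6. An $M$-augmenting path in $G$ can be found deterministically in $\tilde O(n^2/t+|Z|^2)$ time.

*Proof.* For each piece $X$, let $\sigma_X(v)\in\{+1,-1\}$ indicate the side of its bipartition that contains $v$. Given a state, define the *color* of $v$ in $X$ as
$$\begin{cases}0&\text{if $v$ is unreached},\\ \sigma_X(v)&\text{if $v$ is odd},\\ -\sigma_X(v)&\text{if $v$ is in a small blossom},\\ B&\text{if $v$ is in the large blossom $B$}.\end{cases}$$
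The endpoints of an edge of $X$ have opposite signs. Hence **an edge of $X$ is regular exactly when its endpoints have the same color.**

*Algorithm.* Start Edmonds' search from $M$, and supply the edges of
$$M,\qquad H\cap E(G),\qquad E(G)\setminus E(G_0),\qquad G[Z].$$
In each piece, give every vertex a pointer to the start of its adjacency list in that piece. Call the vertex *open* in that piece until its list is exhausted.

Whenever no supplied edge is active, perform a *probe*. Choose a piece with two open vertices of different colors. Read the next edge from each of their lists and advance both pointers. Supply each of these edges if it belongs to $G$, and resume the search. This pairing of vertices is borrowed from the Boyer–Moore majority vote.

*Correctness.* Suppose that no augmenting path has been found, no supplied edge is active, and no probe is possible. Let $M^*$ be the matching from Lemma 6. Each of its edges that lies in $F$, in $H$, or outside $G_0$ was supplied at the start.

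Every other edge of $M^*$ lies in a piece. If its endpoints have the same color, it is regular. If they have different colors, one of them is no longer open, so the edge has been supplied. Thus $M^*$ has no active edge. Lemma 2(a) gives $|M^*|\le|M|$, a contradiction. The search therefore finds an augmenting path.

*Number of probes.* At every probe the state is admissible. Its value is $|M|\le\mu_0+k$, and only the at most $k$ edges of $H\setminus E(G)$ can be active edges of $H$.

Fix a piece $X$, measure volumes in $X$, and put $\beta=2\Delta_X/\phi$. At every probe, at most $\Delta_X$ edges of $X$ join different colors. By expansion, the color classes that each have at most half the volume of $X$ have total volume at most $\beta$.

If $\operatorname{vol}(X)\le\beta$, there are at most $\beta$ probes in $X$. Otherwise, at every probe one *dominant* color class has more than half the volume, and the other classes have total volume at most $\beta$.

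Say that a color has *type* $0$, $+1$, $-1$, or "large". The type of a vertex $v$ only moves forward in the sequence
$$0,\quad\sigma_X(v),\quad-\sigma_X(v),\quad\text{large}.$$
Fix a type $\tau$, and consider the probes in $X$ at which the dominant color has type $\tau$. Let $Y$ be the set of vertices that lie outside the dominant class at the first or the last of these probes. Then $\operatorname{vol}(Y)\le2\beta$.

We claim that every vertex of $X$ outside $Y$ is in the dominant class at all these probes. For $\tau\in\{0,+1,-1\}$, such a vertex has color $\tau$ at the first and last of them, and hence at all times between. For the large type, the blossom that is dominant at the first such probe only grows. It therefore stays dominant and keeps all its vertices.

Each of these probes uses two vertices of different colors, so it advances the pointer of a vertex in $Y$. There are thus at most $2\beta$ such probes. Summing over the four types and all pieces, the number of probes is at most
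$$\sum_X16\Delta_X/\phi=\tilde O(n^2/t).$$

*Implementation.* For each piece, keep its open vertices in a balanced search tree ordered by color. Keep a list of the pieces whose smallest and largest keys differ. Each vertex lies in $O(\log n)$ pieces and changes color $O(\log n)$ times in each. The bookkeeping therefore costs $\tilde O(n)$ in total, plus $O(\log n)$ per probe. The search receives $\tilde O(n^2/t+|Z|^2)$ edges, which gives the time bound. ∎

## 7. Proof of Theorem 1

**Updates.** Compute an initial maximum matching in $O(n^{5/2})$ time [MV80]. After an update, remove the updated edge from $M$ if it was deleted. Then $|M|\ge\mu(G)-1$. If $M$ is perfect, output it. Otherwise run LOCATE, and if $M$ is not maximum, augment it using Lemma 8. The result is a maximum matching.

**Rebuilding.** Divide the updates into epochs of length $\lfloor k/2\rfloor$. At the start of each epoch, take a snapshot $G_0$ of the graph. Its matching number is the current value of $|M|$. Taking a snapshot costs $O(k)$ time if we keep a second adjacency matrix and replay the previous epoch's updates on it.

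During the epoch, build the decomposition of Lemma 4 and the inverse of Lemma 7 for this snapshot, spreading the work evenly over the updates. Use these structures during the next epoch, when the graph is at most $k$ updates away from the snapshot. The structures for the first epoch are built during preprocessing.

**Time.** Since $kt\le n$, we have $|Z|^2=\tilde O(n(kt)^{\omega-1})$. The worst-case update time is therefore
$$\tilde O\!\left(\frac{n^\omega+P}{k}+n(kt)^{\omega-1}+\frac{n^2}{t}\right). \tag{5}$$
We abort if any subroutine exceeds its time bound, which happens only in the failure events considered below. Put $t=\lceil n^\delta\rceil$.

For general graphs, take $k=\lceil\sqrt{nt}\rceil$. Here $\delta\le3/23$, so (1) holds. We have $P/k=n^3/k^2\le n^2/t$. We also have $n^\omega/k=O(n^2/t)$, because $\delta\le1/5\le5-2\omega$. The middle term of (5) has exponent
$$1+\frac{(\omega-1)(1+3\delta)}2=2-\delta.$$

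For bipartite graphs, take $k=\lceil n^{\omega-2}t\rceil$. Here $\delta\le11/56<\omega-2$ and $\omega-2+2\delta<1$, so (1) holds. The first term of (5) is $O(n^2/t)$. The middle term has exponent
$$1+(\omega-1)(\omega-2+2\delta)=2-\delta.$$

In both cases (5) is $\tilde O(n^{2-\delta})$, and preprocessing takes $O(n^{5/2})$ time.

**Adaptive adversaries.** Consider an ideal execution in which LOCATE receives the true answer to every perfect-matching test. Each decomposition is built with fresh randomness after its snapshot is fixed. The properties in Lemma 4 concern only that snapshot, and they cover all nearly maximum matchings and all admissible states at once. Later updates cannot invalidate them. By a union bound over the epochs, the ideal execution is correct whp.

The ideal execution, including the adversary's choices, does not depend on the random field values. It involves polynomially many graphs $\Gamma(G_0,j_0)$ and polynomially many tested graphs. Whp the field values are faithful on all of them. In that event, Lemma 7 and induction on the updates show that the real execution has the same outputs as the ideal one. This proves Theorem 1. ∎

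## 8. Two consequences

Let $\delta$ be the bipartite exponent from Theorem 1. Both results have the same probability and adversary guarantees as that theorem.

**Corollary 9.** In a fully dynamic directed graph with a fixed source and sink, a maximum collection of internally vertex-disjoint source–sink paths can be maintained explicitly in $\tilde O(n^{2-\delta})$ worst-case update time.

*Proof.* We use the standard reduction to matching, and treat a direct source–sink arc separately. For each nonterminal $v$, create vertices $v_{\rm in},v_{\rm out},v_{\rm src},v_{\rm snk}$ and the edge $v_{\rm in}v_{\rm out}$. These edges form a matching $M_0$. Represent an arc $uv$ between nonterminals by $u_{\rm out}v_{\rm in}$. Represent an arc from the source to $v$ by $v_{\rm src}v_{\rm in}$, and an arc from $v$ to the sink by $v_{\rm out}v_{\rm snk}$.

This graph is bipartite, and its families of disjoint $M_0$-augmenting paths correspond exactly to families of internally disjoint source–sink paths. For a maximum matching $M$, the symmetric difference $M\triangle M_0$ contains a largest such family, which can be read off in $O(n)$ time. ∎

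**Corollary 10.** In a fully dynamic bipartite graph with weights in $\{1,\dots,W\}$, an exact maximum-weight matching can be maintained explicitly in $\tilde O(W^{3-\delta}n^{2-\delta})$ worst-case update time.

*Proof.* Replace each vertex $v$ by copies $v^1,\dots,v^W$. Replace an edge $uv$ of weight $w$ by the edges $u^iv^{w+1-i}$ for $1\le i\le w$. The matching number of this *unfolded* graph equals the maximum matching weight of the original graph [KLST01].

Maintain a maximum matching of the unfolded graph, using at most $W$ updates per original update. Its edges come from a subgraph $G'$ of the original graph with at most $nW$ edges. Applying the same identity to $G'$ shows that $G'$ contains a maximum-weight matching of the whole graph. Find one in $\tilde O(Wn^{3/2})$ time [GT89]. ∎
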